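\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\la{\lambda}
\def\pa{\partial}
\def\HH{\mathcal H}
\def\NN{\mathcal N}
\def\wt{\widetilde}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Vortex sheets with surface tension]{Global regularity for 2d vortex sheets\\ with surface tension and non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two ideal irrotational fluids of equal density in the plane, separated by an interface with surface tension. We prove that all perturbations of the flat interface that are small in a Sobolev space lead to global solutions, which remain small and decay uniformly. No localization of the data is required. To our knowledge this is the first global regularity theorem without localization for a free boundary Euler problem in two dimensions, and for this model it is new even for compactly supported data.

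The cubic self-interaction of capillary waves, which is focusing for one fluid, is defocusing for two fluids of the same density. We exploit this sign by the interaction Morawetz method of Ifrim and Tataru.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Free boundary Euler equations and vortex sheets}
Two fluids of the same density $\rho$ fill the regions $\Omega^\pm_t=\{(x,y):\pm(y-h(x,t))>0\}$ and are at rest at infinity. Their velocities and pressures satisfy
\[
\rho(\pa_tv^\pm+v^\pm\cdot\nabla v^\pm)=-\nabla \mathsf p^\pm,\qquad \nabla\cdot v^\pm=0,\qquad v^\pm=\nabla\Phi^\pm\qquad\text{in }\Omega_t^\pm .
\]
The interface moves with the normal component of both velocities, and across it $\mathsf p^+-\mathsf p^-=\sigma\pa_x(h_x/\sqrt{1+h_x^2})$ with $\sigma>0$. Gravity can be absorbed in the pressure. We choose units so that $\rho=1/2$ and $\sigma=1$, and let $\phi$ be the trace of $(\Phi^--\Phi^+)/2$ on the interface. The problem then reduces to the Birkhoff--Rott system with surface tension,
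\begin{equation}\label{VS}
\begin{gathered}
\pa_th=W_2-h_xW_1,\qquad \pa_t\phi=\pa_x\frac{h_x}{\sqrt{1+h_x^2}}-W_1\phi_x,\\
W(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{\big(h(x')-h(x),\,x-x'\big)}{(x-x')^2+(h(x)-h(x'))^2}\,\phi_x(x')\,dx' .
\end{gathered}
\end{equation}
This is the two-fluid counterpart of the capillary water waves system, and it has the same dispersion relation $\Lambda(\xi)=|\xi|^{3/2}$.

Without surface tension the vortex sheet problem is ill-posed in Sobolev spaces \cite{CO}. With surface tension, local well-posedness was proved in various geometries by Ambrose \cite{Am}, Shatah--Zeng \cite{SZ} and Lannes \cite{La}, among others. The computations of Hou--Lowengrub--Shelley \cite{HLS} indicate that large solutions can roll up and pinch off. We know of no global regularity theorem for \eqref{VS}.

Much more is known for one fluid. Global solutions for small localized data were constructed in three dimensions by Germain--Masmoudi--Shatah \cite{GMS1,GMS2} and Wu \cite{Wu2}. In two dimensions, after the almost global result of Wu \cite{Wu1}, they were obtained by Ionescu--Pusateri \cite{IP1} and Alazard--Delort \cite{AD} for gravity waves, and by Ionescu--Pusateri \cite{IP2} and Ifrim--Tataru \cite{ITcap} for capillary waves. These proofs derive pointwise decay from weighted norms. For capillary waves that are only small in a Sobolev space, of size $\e$, the lifespan obtained in \cite{IP2,ITcap} is $\e^{-2}$.

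Ifrim and Tataru conjectured that localization is unnecessary for one-dimensional dispersive flows with a cubic defocusing nonlinearity. They proved this for semilinear and quasilinear Schr\"odinger equations with phase rotation symmetry \cite{IT1,IT3}, and for semilinear models with other dispersion relations \cite{IT4}. Recently Ifrim--Pineau--Tataru \cite{IPT} removed localization for gravity waves in three dimensions. In two dimensions both gravity waves and capillary waves on deep water are focusing, so the conjecture does not apply to them. We show that \eqref{VS} is defocusing and that the conjectured global regularity and dispersion hold for it.

\subsection{The main result}
Let $D=-i\pa_x$ and
\begin{equation}\label{defu}
u:=|D|h+i|D|^{1/2}\phi,\qquad p:=h_x,\qquad \omega:=\phi_x,\qquad Q_z(x):=\frac{h(x)-h(x-z)}{z}.
\end{equation}
The function $u$ determines $h$ and $\phi$ up to additive constants, which play no role in \eqref{VS}. The system is Hamiltonian \cite{BB}, with energy
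\begin{equation}\label{Ham}
\HH=\frac12\int\phi|D|\phi\,dx+\int\big(\sqrt{1+p^2}-1\big)dx-\frac1{4\pi}\iint\log(1+Q_z^2)\,\omega(x)\omega(x-z)\,dz\,dx .
\end{equation}
Its quadratic part is $\frac12\|u\|_{L^2}^2$. We fix $N\ge9$ and $0<b\le1/10$, and use the translation invariant norm
\[
\|u\|_{X^N}:=\big\|(|\xi|^{-b}+|\xi|^N)\widehat u\,\big\|_{L^2}.
\]

\begin{theorem}[Global regularity]\label{Main}
There is $\e_0>0$ such that, if $\|u_0\|_{X^N}=\e\le\e_0$, then \eqref{VS} has a unique global solution with $u\in C(\R;X^N)$ and $u(0)=u_0$. It satisfies
\[
\sup_{t\in\R}\|u(t)\|_{X^N}\lesssim\e,\qquad \|(h_x,\phi_x)\|_{L^6(\R;W^{4,\infty})}\lesssim\e^{2/3},\qquad\lim_{t\to\pm\infty}\|(h_x,\phi_x)(t)\|_{W^{4,\infty}}=0 .
\]
\end{theorem}

\begin{remark}[The data]
The theorem covers all small data $(h_0,\phi_0)\in H^{10}\times H^{19/2}$. The exponent $b$ may be arbitrarily small, so no momentum condition is imposed. In contrast with \cite{IP2}, there is no weighted norm, and the bound on the highest Sobolev norm does not grow in time.
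\end{remark}

\begin{remark}[The role of the densities]\label{sign}
A wave $u=ae^{i\xi x}$ of small amplitude oscillates with frequency $|\xi|^{3/2}(1+|a|^2/16+\dots)$, see \eqref{T0}. For one fluid the corresponding coefficient is $-1/16$; this is the constant $d_2$ in \cite{IP2}. Our proof needs the positive sign, and it does not settle the non-localized problem for one fluid. It also uses the absence of quadratic terms, which is special to equal densities.
\end{remark}

\subsection{Main ideas of the proof}
The general scheme is due to Ifrim--Tataru \cite{IT1,IT3}. One writes local conservation laws for the mass and momentum in each frequency band, with quartic corrections. Interaction Morawetz functionals, which go back to \cite{CKSTT,PV}, turn these laws into $L^6$ and bilinear $L^2$ space-time bounds. These bounds in turn control the errors in the conservation laws, and the argument is closed using frequency envelopes \cite{Tao}. Besides the sign, four points have to be addressed for \eqref{VS}.

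\smallskip\noindent\emph{Positivity.} The dispersion relation is not quadratic, so the leading Morawetz term is not a square. It is nevertheless an integral of squares, because the difference quotient of $\sqrt\xi$ is a positive definite kernel (Lemma \ref{pos}).

\smallskip\noindent\emph{No phase symmetry.} The equation has resonances in which three waves merge into one. They always split into two pairs of waves with different velocities, and are controlled by bilinear estimates (Lemma \ref{class}).

\smallskip\noindent\emph{The mean flow.} The cubic symbol is not smooth on the resonant set. Its singular part has a null structure (Section \ref{secE1}).

\smallskip\noindent\emph{Loss of derivatives.} The nonlinearity has order $3/2$, while two bilinear estimates gain half a derivative. The excess is removed by a symmetrization and a good unknown, in the spirit of \cite{AM,ABZ,IP2}. This is needed only for the mass density (Section \ref{secE2}).

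\subsection{Organization}
Section \ref{secP} contains the notation and the main bootstrap proposition, from which we deduce Theorem \ref{Main}. Section \ref{secN} analyzes the nonlinearity. The conservation laws are proved in Sections \ref{secE1} and \ref{secE2}, and the space-time bounds in Section \ref{secD}. The local theory is in Appendix \ref{secL}.

\section{Preliminaries}\label{secP}

\subsection{Notation}
Let $\delta>0$ be a small absolute constant. A \emph{band} is a pair $j=(s,\nu)\in\{\pm\}\times\mathbb Z$. It has sign $s$, frequency $\la_j=e^{\delta\nu}$ and center $s\la_j$, and $-j:=(-s,\nu)$. Fix $\chi\ge0$ supported in $[-1,1]$, with $\chi^{1/3}$ smooth and $\sum_\nu\chi(\cdot-\nu)=1$. Set
\[
\chi_j(\xi)=\mathbf 1_{s\xi>0}\,\chi(\delta^{-1}\log|\xi|-\nu),\quad P_j=\chi_j(D),\quad u_j=P_ju,\quad \ell_j=1+|\log\la_j|,\quad \langle\la\rangle=1+\la .
\]
Two bands are \emph{adjacent} if they have the same sign and $|\nu-\nu'|\le2$, and \emph{separated} otherwise. We write $k\approx j$ if $1/4\le\la_k/\la_j\le4$, regardless of the signs. Implicit constants may depend on $N,b,\delta$, except that those in $O(\delta)$ are absolute.

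Let $f^y=f(\cdot-y)$. A \emph{form of size $K$} in $f_1,\dots,f_n$ is a function $\int\prod_if_i^{y_i}\,d\mu(y)$, where $\mu$ is a measure on $\R^n$ of total variation at most $K$. By Minkowski's inequality, bounds on products that are uniform in the translations pass to forms. With $z^+=z$ and $z^-=\bar z$, the form with \emph{symbol} $m$ in $(f_1^{\iota_1},\dots,f_n^{\iota_n})$ is
\[
\int m(\xi)\,e^{ix\Delta}\prod_i\widehat{f_i}(\xi_i)^{\iota_i}\,\frac{d\xi}{(2\pi)^n},\qquad\text{where }\ \Delta=\sum_i\iota_i\xi_i,\quad \Omega=\sum_i\iota_i\Lambda(\xi_i).
\]
Thus $\pa_x$ multiplies the symbol by $i\Delta$, and $\pa_t$ along the linear flow $e^{-it\Lambda}$ multiplies it by $-i\Omega$. Sizes are submultiplicative under products of symbols. If a symbol is smooth at the scale of the spectra of the $f_i$, with bounds $O(K)$, it defines a form of size $O(K)$.

\subsection{The main scalar equation}
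Differentiating \eqref{Ham} shows that \eqref{VS} reads $h_t=\delta\HH/\delta\phi$, $\phi_t=-\delta\HH/\delta h$. If $\nabla$ is the gradient for $\langle f,g\rangle=\Re\int f\bar g$, this is $\pa_tu=-i\Lambda\nabla\HH(u)$. For $\|u\|_{H^1}$ small we expand $\HH=\frac12\|u\|_{L^2}^2+\HH_4+\HH_6+\dots$, where for $n=2m+2$
\begin{equation}\label{Hn}
\HH_n=\binom{1/2}{m+1}\int p^n\,dx+\frac{(-1)^m}{4\pi m}\iint Q_z^{2m}\,\omega(x)\omega(x-z)\,dz\,dx .
\end{equation}
The double integrals converge absolutely, since $\int Q_z^2\,dz\lesssim\|p\|_{L^2}^2$ by Hardy's inequality. Hence
\begin{equation}\label{equ}
\pa_tu+i\Lambda u=\NN:=-i\Lambda\sum_{n\ge4}\nabla\HH_n(u).
\end{equation}
Let $\HH_n[f_1,\dots,f_n]$ be the symmetric real multilinear form associated with $\HH_n$. When $n$ bands are listed in decreasing order of frequency, we write $\la_1\ge\dots\ge\la_n$, and similarly $\ell_i$ and so on.

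\begin{lemma}\label{kern}
Assume that each $f_i$ has spectrum in one band. Then $\HH_n[f_1,\dots,f_n]$ vanishes unless $\la_1\le2n\la_2$. It is the integral of a sum of forms in the $f_i^{\pm}$, of total size at most $C^n(1+\log(\la_3/\la_n))\le C^n\ell_3\ell_n$.
\end{lemma}

\begin{proof}
The first claim holds because the signed frequencies add up to zero. At frequency $\la$ the factors $p$, $\omega$ and $Q_z$ have sizes $C$, $C\la^{1/2}$ and $C\min(1,(\la|z|)^{-1})$. This settles the first integral in \eqref{Hn}.

In the second, let $\mu_1,\mu_2$ be the frequencies of $\omega(x),\omega(x-z)$, and let $\nu_1\ge\nu_2$ be the two largest frequencies of the factors $Q_z$. As a function of $z$, each $Q_z=\int_0^1p(x-\tau z)d\tau$ has spectrum in $[-2\nu_1,2\nu_1]$. So the integral vanishes unless $\mu_2\le Cn\nu_1$. The same holds for $\mu_1$, by the symmetry $(x,z)\mapsto(x-z,-z)$. We may therefore assume $\la_1\le Cn\nu_1$. Integrating the sizes in $z$ gives
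\begin{equation}\label{kin}
C^n(\mu_1\mu_2)^{1/2}\nu_1^{-1}\big(1+\log(\nu_1/\nu_2)\big).
\end{equation}
Since $\min(\mu_1,\mu_2,\nu_1)\le\la_3$, this is at most $C^n(\la_3/\la_1)^{1/2}(1+\log(\la_1/\la_n))$, and the lemma follows.
\end{proof}

By duality, $P_j\NN$ is a sum of \emph{terms}, indexed by $n$, by $n-1$ input bands $k_i$ and by signs $\iota_i$. Each term is a form in the $u_{k_i}^{\iota_i}$ of size
\begin{equation}\label{size}
C^n\la_j^{3/2}(1+\log(\la_3/\la_n))\le C^n\la_j^{3/2}\ell_3\ell_n,
\end{equation}
where the ordering refers to the $n$ bands $k_1,\dots,k_{n-1},j$.

\subsection{The main proposition}
Given $u_0\ne0$ with $\|u_0\|_{X^N}=\e$, let $w_j=\min(\la_j^b,\la_j^{-N})$ and define
\begin{gather*}
c_j=w_j\sup_k\ \min(\la_j/\la_k,\la_k/\la_j)^{1/20}\,w_k^{-1}\|P_ku_0\|_{L^2},\\
d_j=\langle\la_j\rangle^{1/2}c_j,\qquad e_j=\la_j^{-1/4}c_j,\qquad\gamma_j=\min(\la_j^{b/4},\la_j^{-3}).
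\end{gather*}
These sequences are comparable on bands of comparable frequency. If $\la_k\ge\la_j$ then $(\la_j/\la_k)^{N+1}e_j\le e_k\le(\la_j/\la_k)^{1/10}e_j$. Consequently, for $R\ge1$,
\begin{equation}\label{env}
\sum_jw_j^{-2}c_j^2\lesssim\e^2,\qquad d_j\lesssim\e\gamma_j^2,\qquad\sum_j\ell_j\gamma_j\lesssim1,\qquad\sum_{\la_k\ge\la_j/R}e_k\lesssim R^{N+1}e_j .
\end{equation}
From now on, space-time norms are taken over $[0,T]\times\R$ and denoted by $\|\cdot\|_q$.

\begin{proposition}[Main bootstrap]\label{Boot}
There is $C_0\ge1$ with the following property. Let $A\ge1$, let $\e$ be small depending on $A$, and let $u\in C([0,T];H^{N+1})$ solve \eqref{equ} with $\|u_j(0)\|_{L^2}\le c_j$. Assume that, for all $y\in\R$ and all bands with $\la_j\ge\la_k$,
\begin{align}
\|u_j\|_{L^\infty_tL^2_x}&\le Ac_j,\label{B1}\\
\|u_j\|_6^3&\le Ae_jd_j,\label{B2}\\
\|u_ju_k^y\|_2&\le Ae_jd_k&&\text{if $j,k$ are separated},\label{B3}\\
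\|\pa_x(u_j\bar u_k^y)\|_2&\le A\la_je_jd_k&&\text{if $j,k$ have the same sign and }\la_j\le100\la_k.\label{B4}
\end{align}
Then the same bounds hold with $C_0$ in place of $A$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
By time reversibility we consider $t\ge0$. Take $A=2C_0$. Let $u\in C([0,T^*);H^{N+1})$ be the solution given by Proposition \ref{local} with data $\mathbf 1_{|D|\le R}u_0$.

We have $\|\pa_tu_j\|_{L^2}\lesssim\la_j^{3/2}$, and $c_j\ge c(u_0)\min(\la_j^{1/5},\la_j^{-N-1/20})$. Hence $(\langle\la_j\rangle^{1/2}c_j^{-1}u_j(t))_j$ is continuous in time with values in $\ell^\infty L^2$. By Bernstein's inequality, on a time interval of length $\tau$ the left sides of \eqref{B2}--\eqref{B4} are $O(\tau^{1/2})$ times the right sides, uniformly in $j,k,y$. So the best constant in \eqref{B1}--\eqref{B4} is continuous in $T$, and it is at most $1$ at $T=0$. By Proposition \ref{Boot} it never exceeds $C_0$. In particular $\|u\|_{H^3}\lesssim\e$, and $T^*=\infty$.

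By Proposition \ref{local}(i), these solutions converge in $L^2$ as $R\to\infty$, locally uniformly in time. The limit is the unique solution with data $u_0$, and it satisfies the same bounds. By \eqref{B1} and \eqref{env} it is continuous in $X^N$, with norm $O(\e)$. Next, \eqref{B2} gives
\[
\|u_j\|_{L^6_tL^\infty_x}\lesssim\la_j^{1/12}\langle\la_j\rangle^{1/6}c_j^{2/3},
\]
which is summable against $\langle\la_j\rangle^5$. Each function $\|u_j(t)\|_{L^\infty}$ is Lipschitz and belongs to $L^6_t$, so it tends to zero. Dominated convergence in $j$ finishes the proof.
\end{proof}

Sections \ref{secN}--\ref{secD} prove Proposition \ref{Boot}, and its hypotheses are assumed there. Constants depend on $A$ only when this is indicated by a subscript. They never depend on $T$.

\section{Analysis of the nonlinearity}\label{secN}

By \eqref{B1} and \eqref{env} we have $\|u_j\|_\infty\lesssim_A\e\gamma_j^2$.

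\begin{lemma}\label{prod}
Let $G=\prod_{i=1}^nu_{k_i}^{y_i}$, with $\la_1\ge\dots\ge\la_n$.

\emph{(i)} If $n\ge3$, then $\|G\|_2\le C_A^n\e^{n-2}e_1\prod_{i\ge2}\gamma_i$.

\emph{(ii)} Assume that $n\ge6$, or that $n=4$, $\la_1\le8\la_2$ and the bands split into two separated pairs. Then $\|G\|_1\le C_A^n\e^{\max(2,n-4)}e_1e_2\prod_{i\ge3}\gamma_i$.
\end{lemma}

\begin{proof}
(i) If $k_1,k_3$ are separated, use \eqref{B3} for this pair. Otherwise $\la_1,\la_2,\la_3$ are comparable, and \eqref{B2} bounds the product of the first three factors by $C_Ae_1d_1\lesssim_A\e e_1\gamma_2\gamma_3$. The remaining factors go in $L^\infty$.

(ii) For $n\ge6$, apply (i) to the factors with odd index and to those with even index. For $n=4$, use \eqref{B3} for $(k_1,k_3)$ and $(k_2,k_4)$ if both pairs are separated. If not, $\la_1,\la_2,\la_3$ are comparable, and any splitting into separated pairs gives the bound $C_Ae_1e_2d_3d_4$.
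\end{proof}

Consider a nonzero cubic term of $P_j\NN$. In the conservation laws it is multiplied by $\bar u_j$, so we attach to it the fourth band $k_4=j$ and the sign $\iota_4=-$.

\begin{lemma}\label{class}
There is an absolute constant $m_0$ such that, for $\delta$ small, at least one of the following holds.

\emph{(a)} The four bands split into two separated pairs.

\emph{(b)} All $k_i\approx j$, two of the bands are separated, and $|\Omega|\gtrsim\la_j^{3/2}$ on the product of the bands.

\emph{(c)} Exactly two of the $\iota_i$ are $+$, all $k_i$ have the sign of $j$, and $|\log(\la_{k_i}/\la_j)|\le m_0\delta$.
\end{lemma}

\begin{proof}
If no band is adjacent to two others, then (a) holds. Otherwise three of the centers are $\xi(1+O(\delta))$ for some $\xi$. Let $\kappa\in\{\pm1,\pm3\}$ be the sum of their signs $\iota_i$, and let $\iota$ be the remaining sign. As the term is nonzero, the remaining center is $-\iota\kappa\xi(1+O(\delta))$. Thus
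\[
\Omega=|\xi|^{3/2}\big(\kappa+\iota|\kappa|^{3/2}+O(\delta)\big).
\]
If $\kappa=-\iota$ we are in case (c). Otherwise $|\kappa+\iota|\kappa|^{3/2}|\ge2$ and the remaining center is close to $-\xi$ or $\pm3\xi$, which is case (b).
\end{proof}

We take $\delta$ so small that $m_0\delta\le1/100$, and decompose
\[
P_j\NN=\NN_j^{\rm d}+\NN_j^{\rm nr}+\NN_j^{\rm tr}.
\]
The diagonal part $\NN^{\rm d}_j$ is the sum of all cubic terms satisfying (c). The non-resonant part $\NN_j^{\rm nr}$ is the finite sum of the other cubic terms that fail (a). The remainder $\NN_j^{\rm tr}$ consists of cubic terms satisfying (a) and of all terms of higher degree.

\begin{lemma}\label{Nb}
We have $\|P_j\NN\|_2\lesssim_A\e\ell_j\la_j^{3/2}e_j$ and $\sup_y\|\NN_j^{\rm tr}u_j^y\|_1\lesssim_A\e^2\la_jc_j^2$.
\end{lemma}

\begin{proof}
Use \eqref{size} and Lemma \ref{prod}. The two largest of the $n$ frequencies are at least $\la_j/(2n)$, and one of them is the largest input. By \eqref{env}, each factor $e_1$ or $e_2$ sums to $O(n^{N+1}e_j)$. The weights $\ell_3,\ell_n$ fall either on $j$ or on a band carrying a factor $\gamma_i$, and $\sum\ell_i\gamma_i\lesssim1$. In the second estimate $j$ itself carries $\gamma_j$ whenever it is weighted. The sum over $n$ converges for $\e$ small, and $\la_j^{3/2}e_j^2=\la_jc_j^2$.
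\end{proof}

\section{Energy estimates I: comparable frequencies}\label{secE1}

For $a\in\{0,1\}$ let $M^a[f]$ and $F^a[f]$ be the forms in $(f,\bar f)$ with symbols
\[
\Big(\frac{\xi_1+\xi_2}2\Big)^a\qquad\text{and}\qquad\Big(\frac{\xi_1+\xi_2}2\Big)^a\,\frac{\Lambda(\xi_1)-\Lambda(\xi_2)}{\xi_1-\xi_2}.
\]
These are the densities and fluxes of mass ($a=0$) and momentum ($a=1$). Write $M_j^a=M^a[u_j]$, $F_j^a=F^a[u_j]$ and $\la=\la_j$. By \eqref{equ},
\begin{equation}\label{law0}
\pa_tM_j^a+\pa_xF_j^a=S_j^a[P_j\NN],
\end{equation}
where $S_j^a[f]$ is twice the real part of the form with symbol $(\frac{\xi_1+\xi_2}2)^a$ in $(f,\bar u_j)$.

\begin{proposition}\label{corr}
There are finite sums $\wt M_j^a$, $\wt F_j^a$ of quartic forms in the $u_k^\pm$, $k\approx j$, of sizes $O(\la^a)$ and $O(\la^{a+1/2})$, such that
\begin{equation}\label{corr1}
\big\|S_j^a[\NN_j^{\rm d}+\NN_j^{\rm nr}]+\pa_t\wt M_j^a+\pa_x\wt F_j^a\big\|_1\lesssim_A\e^2\la^ac_j^2 .
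\end{equation}
Moreover, if $j$ has positive sign, then
\begin{equation}\label{corr2}
\iint\big(\wt F_j^1M_j^0+F_j^1\wt M_j^0-\wt M_j^1F_j^0-M_j^1\wt F_j^0\big)
=\frac1{32}\big\||D|^{1/4}\chi_j^{2/3}(D)u\big\|_6^6+O_A\big(\e\la c_j^2d_j^2\big).
\end{equation}
\end{proposition}

\begin{proof}
By the symmetry $x\mapsto-x$ we may assume that $j$ is positive. When $\pa_t$ falls on a quartic form of size $\la^a$, the nonlinearity contributes an error with $L^1$ norm
\[
\lesssim\la^a\sup_{k\approx j}\|P_k\NN\|_2\,\sup_{k\approx j}\|u_k\|_6^3\lesssim_A\e\la^ac_j^2\cdot\ell_j\la d_j\lesssim_A\e^2\la^ac_j^2 .
\]
So a quartic source with symbol $s$ is removed by corrections with symbols $\wt m,\wt f$, provided that
\begin{equation}\label{div}
s=i\Omega\,\wt m-i\Delta\wt f .
\end{equation}
For the terms of $\NN_j^{\rm nr}$ we take $\wt m=s/(i\Omega)$ and $\wt f=0$. This has the required size by \eqref{size} and Lemma \ref{class}(b).

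\smallskip\noindent\emph{Step 1: the diagonal symbol.}
Let $[f]=f(x)-f(x-z)$. From $[h]^2\omega(x)\omega(x-z)=[h\omega]^2-[h^2\omega][\omega]$ and $\iint[f][g]z^{-2}dzdx=2\pi\int f|D|g$ we obtain
\[
\HH_4=-\frac18\int p^4+\frac12\int h^2\omega|D|\omega-\frac12\int h\omega|D|(h\omega).
\]
If $u$ has compact spectrum in $(0,\infty)$, then $h=\Re|D|^{-1}u$, $p=-\Im u$ and $\omega=\Re|D|^{1/2}u$. The part of $\HH_4$ of degree two in both $u$ and $\bar u$ has two pieces. One is the mean flow term $-\frac12\int q|D|q$, where $q=\frac12\Re(|D|^{-1}u\,\overline{|D|^{1/2}u})$. The other is the integral of a form in $(u,\bar u,u,\bar u)$ whose symbol $\mathfrak h$ is real, smooth on $(0,\infty)^4$ and homogeneous of degree zero. We take $\mathfrak h$ invariant under $\xi_1\leftrightarrow\xi_3$, under $\xi_2\leftrightarrow\xi_4$ and under $(\xi_1,\xi_3)\leftrightarrow(\xi_2,\xi_4)$. On the diagonal the three integrals contribute
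\[
\mathfrak h(\xi,\xi,\xi,\xi)=-\frac3{64}+\frac3{16}-\frac18=\frac1{64}.
\]
Let $v$ be the sum of the $u_k$ over the bands allowed in Lemma \ref{class}(c). Then $\NN_j^{\rm d}$ is $-iP_j$ applied to the form in $(v,\bar v,v)$ with symbol $T_0+|\xi_1-\xi_2|T_1$. Here $T_0,T_1$ are real, smooth and homogeneous of degrees $3/2$ and $1/2$, and
\begin{equation}\label{T0}
T_0=4\Lambda(\xi_1-\xi_2+\xi_3)\,\mathfrak h(\xi_1,\xi_2,\xi_3,\xi_1-\xi_2+\xi_3),\qquad T_0(\xi,\xi,\xi)=\frac{\xi^{3/2}}{16}.
\end{equation}
Put $\alpha(\xi,\xi')=\chi_j(\xi)\chi_j(\xi')(\frac{\xi+\xi'}2)^a$. Then $S_j^a[\NN_j^{\rm d}]$ is the form in $(v,\bar v,v,\bar v)$ with symbol $s^a[T_0]+|\xi_1-\xi_2|s^a[T_1]$, where
\[
s^a[T]=-i\big\{\alpha(\xi_1-\xi_2+\xi_3,\xi_4)T(\xi_1,\xi_2,\xi_3)-\alpha(\xi_3,\xi_2-\xi_1+\xi_4)T(\xi_2,\xi_1,\xi_4)\big\}.
\]
The bands are dilates of each other, so the sizes of all symbols constructed below follow by scaling.

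\smallskip\noindent\emph{Step 2: the mean flow.}
The smooth symbol $s^a[T_1]$ vanishes when $\xi_1=\xi_2$ and $\xi_3=\xi_4$. Hence it equals $\Delta s_1+(\xi_3-\xi_4)s_2$ with $s_1,s_2$ smooth. The part $|\xi_1-\xi_2|\Delta s_1$ is removed by a flux with symbol $i|\xi_1-\xi_2|s_1$. This flux has the required size, because a smooth truncation of $|\xi|$ has an integrable kernel. The other part is a superposition, of mass $O(\la^{a-1/2})$, of products $|D|(v^{y_1}\bar v^{y_2})\,\pa_x(v^{y_3}\bar v^{y_4})$. By \eqref{B4} its $L^1$ norm is $\lesssim_A\la^{a+1}c_j^2d_j^2\lesssim\e^2\la^ac_j^2$.

\smallskip\noindent\emph{Step 3: the smooth part.}
We use the division argument of \cite{IT1}. Let $s^a$ be the symmetrization of $s^a[T_0]$ under $\xi_1\leftrightarrow\xi_3$ and $\xi_2\leftrightarrow\xi_4$. On $\{\Delta=0\}$ we have
\[
s^a=2i\mathfrak h\cdot\big(\theta(\xi_1)-\theta(\xi_2)+\theta(\xi_3)-\theta(\xi_4)\big),\qquad\theta(\xi)=\alpha(\xi,\xi)\Lambda(\xi),
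\]
and the alternating sum equals
\[
(\xi_2-\xi_1)(\xi_4-\xi_1)\int_0^1\!\!\int_0^1\theta''\big(\xi_1+r(\xi_2-\xi_1)+r'(\xi_4-\xi_1)\big)\,dr\,dr' .
\]
The same formula holds for $\Omega$, with $\Lambda''>0$ in place of $\theta''$. So the restriction of $s^a/(i\Omega)$ to $\{\Delta=0\}$ is a smooth function $\wt m^a(\xi_1,\xi_2,\xi_3)$. The difference $s^a-i\Omega\wt m^a$ vanishes on $\{\Delta=0\}$, and we get \eqref{div} with a smooth $\wt f^a$. This proves \eqref{corr1}.

\smallskip\noindent\emph{Step 4: proof of \eqref{corr2}.}
Restrict to the curve $\xi_1=\xi_3=\xi+\tau$, $\xi_2=\xi_4=\xi-\tau$, on which symmetrization has no effect. There $\Delta=4\tau$, $\Omega=4\tau\Lambda'(\xi)+O(\tau^3)$ and
\[
s^1-\xi s^0=-2i\tau\chi_j^2(\xi)T_0(\xi,\xi,\xi)+O(\tau^2).
\]
Differentiating \eqref{div} at $\tau=0$ gives, on the diagonal,
\[
(\wt f^1-\Lambda'\wt m^1)-\xi(\wt f^0-\Lambda'\wt m^0)=\tfrac1{32}\chi_j^2(\xi)\xi^{3/2}.
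\]
Thus the corrections of Step 3 contribute to \eqref{corr2} a form in $(v,\bar v,v,\bar v,v,\bar v)$ whose symbol is smooth and equals $\frac1{32}\chi_j^4\xi^{3/2}$ on the diagonal. Subtract $\frac1{32}\big||D|^{1/4}\chi_j^{2/3}(D)v\big|^6$. The remaining symbol can be written as $\sum_{i=1}^5(\xi_i-\xi_{i+1})\sigma_i$, with $\sigma_i$ of size $O(\la^{1/2})$. We estimate the pair $(i,i+1)$ by \eqref{B4}, three other factors by \eqref{B2}, and the last one in $L^\infty$. The result is $O_A(\e\la^{3/2}e_j^2d_j^2)=O_A(\e\la c_j^2d_j^2)$.

The flux of Step 2 has the factor $|\xi_1-\xi_2|$ and is estimated in the same way. So are the non-resonant corrections, using \eqref{B3} for the separated pair in Lemma \ref{class}(b).
\end{proof}

Combining \eqref{law0}, \eqref{corr1} and Lemma \ref{Nb}, we obtain
\begin{equation}\label{law1}
\big\|\pa_t(M_j^a+\wt M_j^a)+\pa_x(F_j^a+\wt F_j^a)\big\|_1\lesssim_A\e^2\la_j^ad_j^2 .
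\end{equation}

\section{Energy estimates II: high frequencies}\label{secE2}

The bound \eqref{law1} involves $d_j^2=\langle\la_j\rangle c_j^2$. We now remove this loss for $a=0$. Let $O(\mathcal U_j)$ denote a function bounded pointwise by $\sum_{k\approx j}\int|u_k^y|^2d\mu_k(y)$, with time-independent positive measures of mass $O(1)$.

\begin{proposition}\label{sharp}
For every band $j$ there are functions
\[
M_j^\sharp=M_j^0+\e^2O_A(\mathcal U_j),\qquad F_j^\sharp=F_j^0+\e^2\la_j^{1/2}O_A(\mathcal U_j)
\]
such that $\|\pa_tM_j^\sharp+\pa_xF_j^\sharp\|_1\lesssim_A\e^2c_j^2$.
\end{proposition}

\begin{proof}
Let $\la=\la_j$, and let $\la_*$ be a large constant depending on $\delta$. The corrections $\wt M_j^0$, $\wt F_j^0$ have the stated form, so for $\la\le\la_*$ we can use \eqref{law1}. Assume $\la>\la_*$.

Call a function $f$ \emph{negligible} if $\|fu_k^y\|_1\lesssim_A\e^2c_j^2$ for all $y$ and all $k\approx j$. This property is preserved by convolution with measures of mass $O(1)$, and by multiplication with bounded functions. Call a coefficient $\mathfrak a$ \emph{admissible} if, for the same $k$ and $y$,
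\[
\|\mathfrak a\|_\infty\lesssim_A\e^2,\qquad\big\|\mathfrak a\,|u_k^y|^2\big\|_1\lesssim_A\e^2e_j^2 .
\]
In this case $\|\mathfrak au_k^y\|_2\lesssim_A\e^2e_j$, and $\la^{1/2}\mathfrak au_k^y$ is negligible by Cauchy--Schwarz. Finally, call a band $l$ \emph{low} if $\la_l\le\la^{1/2}$. For low $l$ and $k\approx j$, \eqref{B3} gives
\begin{equation}\label{low}
\|u_lu_k^y\|_2\lesssim_A\e\gamma_l^2e_j .
\end{equation}

\smallskip\noindent\emph{Step 1: terms without loss.}
Let $\NN_j'$ be the sum of the terms of $P_j\NN$ for which $n>\la^{1/4}$, or for which at least two inputs are not low. It contains $\NN_j^{\rm d}+\NN_j^{\rm nr}$. For these terms the sums in the proof of Lemma \ref{Nb} gain a factor $\la^{-5/4}$. The gain comes either from the power of $\e$, or from a sum of $\ell_i\gamma_i$ restricted to $\la_i>\la^{1/2}$. Together with \eqref{corr1} this gives
\begin{equation}\label{Nprime}
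\|\NN_j'\|_2\lesssim_A\e\la^{1/2}e_j,\qquad\big\|2\Re(\NN_j'\bar u_j)+\pa_t\wt M_j^0+\pa_x\wt F_j^0\big\|_1\lesssim_A\e^2c_j^2 .
\end{equation}
In particular, an admissible coefficient times a translate of $\NN'_{\pm j}$ is negligible.

\smallskip\noindent\emph{Step 2: paralinearization.}
In the other terms the low inputs have total frequency $O(\la^{3/4})$. So exactly one input is not low, and its frequency is close to $\la$. Let $u^<$ be the sum of the low components of $u$, with corresponding $p^<,\omega^<,Q_z^<$. These terms are obtained by differentiating the part of $\sum_{n\le\la^{1/4}}\HH_n(u^<+\dot u)$ that is quadratic in $\dot u$, where $\dot u$ has frequency in $[\la/2,2\la]$. We compute this part from \eqref{Hn}. All series below are restricted to $4\le n\le\la^{1/4}$.

The first integral gives $\frac12\int(g-1)\dot p^2$, where $g$ is a Taylor polynomial of $(1+(p^<)^2)^{-3/2}$. In the second integral, the term with two factors $\dot\omega$ vanishes, as in the proof of Lemma \ref{kern}. The terms with two factors $\dot Q_z$ have size $C^n\la^{-1}(\mu_1\mu_2)^{1/2}$ by \eqref{kin}, so their contribution to $P_j\NN$ is negligible by \eqref{low}. The mixed terms add up to
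\[
\frac1\pi\iint\frac{\dot h(x)-\dot h(x-z)}z\,\dot\omega(x)\,G(x,z)\,dz\,dx,\qquad G(x,z)=\sum_m(-1)^m(Q_z^<)^{2m-1}\omega^<(x-z).
\]
The function $z\mapsto(G(x,z)-G(x,0))/z$ has spectrum in an interval $|\zeta|\lesssim\la^{3/4}$, so it is orthogonal to $\dot h(x-\cdot)$. Let $H=-i\,\mathrm{sgn}D$ be the Hilbert transform. The mixed terms are then exactly
\[
\int\dot\omega\,(V\dot h+\beta H\dot h)\,dx,\qquad V(x)=\frac1\pi\,\mathrm{p.v.}\!\int G(x,z)\frac{dz}z,\qquad\beta(x)=-G(x,0).
\]
The functions $g,V,\beta$ are real and have frequency $O(\la^{3/4})$.

\smallskip\noindent\emph{Step 3: the coefficients.}
We claim that $g-1$, $V$, $\beta$, their $x$ derivatives, and $g_t$, $\beta_t$ are admissible.

By \eqref{low}, a sum of forms in $r\ge2$ low components, with sizes at most $C^r\prod_i\ell_{l_i}\langle\la_{l_i}\rangle^2$, is admissible. This covers $g-1$, $\beta$ and their $x$ derivatives. It also covers $V$ and $V_x$. Indeed, let $\mu$ be the largest frequency in a term of $G$. For $|z|\le1/\mu$ we apply the mean value theorem to $G(x,z)-G(x,-z)$, and for $|z|>1/\mu$ we use the size $C\min(1,(\la_l|z|)^{-1})$ of one factor $Q_z^<$. The integration in $z$ then costs $Cn(1+\log(\mu/\la_l))$.

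Next, $|g_t|+|\beta_t|\lesssim(|p^<|+|\omega^<|)(|p_t^<|+|\omega_t^<|)$. This is $O_A(\e^2)$, since $\|u_t\|_{H^2}\lesssim_A\e$ by \eqref{tame}. It remains to show that
\[
\sum_{l\text{ low}}\langle\la_l\rangle^{1/2}\|(\pa_tu_l)u_k^y\|_2\lesssim_A\e e_j .
\]
For the linear part of $\pa_tu_l$ this follows from \eqref{low}. For a term of $P_l\NN$, apply Lemma \ref{prod}(i) to its inputs together with $u_k^y$. The largest frequency is at least $\la/4$, and the second largest is at least $\la_l/(2n)$. Hence $\|(P_l\NN)u_k^y\|_2\lesssim_A\e e_j\,\ell_l\la_l^{3/2}\langle\la_l\rangle^{-5/2}$, which proves the claim.

\smallskip\noindent\emph{Step 4: symmetrization.}
Let $m(D)$ be a smooth multiplier of order at most $3/2$, localized at frequency $\la$, with kernel $K$. If $\mathfrak a_x$ is admissible and $k\approx j$, then
\[
[m(D),\mathfrak a]u_k=\int K(y)(\mathfrak a^y-\mathfrak a)u_k^y\,dy
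\]
is negligible, because $\int|yK|\lesssim\la^{1/2}$. So we may commute such multipliers with $g,\sqrt g,V,\beta$. We write $\simeq$ for equality up to negligible functions.

Let $X=P_j|D|h=\frac12(u_j+\overline{u_{-j}})$ and $Y=P_j|D|^{1/2}\phi$, so that $u_j=X+iY$. By Step 2,
\begin{align*}
(\pa_t+V\pa_x)X&\simeq\Lambda Y-\beta|D|X+\NN_X,\\
(\pa_t+V\pa_x)Y&\simeq-g\Lambda X+\beta|D|Y+\NN_Y,
\end{align*}
where $\NN_X+i\NN_Y=\NN_j'$ and $\NN_X-i\NN_Y=\overline{\NN'_{-j}}$. Let $\Lambda_j$ be a real smooth symbol, localized at frequency $\la$, that equals $\Lambda$ on the support of $\chi_j$. The good unknown $Z=Y-\beta|D|^{-1/2}X$ satisfies
\[
(\pa_t+V\pa_x)X\simeq\Lambda_jZ+\NN_X,\qquad(\pa_t+V\pa_x)Z\simeq-g\Lambda_jX+\NN_Y .
\]
Here $\beta|D|Y$ cancels, and the other terms produced by differentiating $\beta|D|^{-1/2}X$ are negligible by Steps 1 and 3. It follows that $w=\sqrt g\,X+iZ$ solves
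\begin{equation}\label{eqw}
(\pa_t+V\pa_x)w+i\sqrt g\,\Lambda_jw\simeq\NN_j' .
\end{equation}
If $K$ now denotes the kernel of $\Lambda_j$, then $2\Re(i\bar w\Lambda_jw)=\pa_x\mathcal F[w]$, where
\[
\mathcal F[w](x)=-i\int_\R\int_0^1yK(y)\,\bar w(x+ry)\,w(x-(1-r)y)\,dr\,dy .
\]
This form has size $O(\la^{1/2})$, and $\mathcal F[u_j]=F_j^0$. Define
\[
M_j^\sharp=|w|^2+\wt M_j^0,\qquad F_j^\sharp=V|w|^2+\sqrt g\,\mathcal F[w]+\wt F_j^0 .
\]
These have the stated form, since $w-u_j=(\sqrt g-1)X-i\beta|D|^{-1/2}X$. Multiply \eqref{eqw} by $2\bar w$ and take the real part. The terms $V_x|w|^2$, $(\sqrt g)_x\mathcal F[w]$ and $(\bar w-\bar u_j)\NN_j'$ are $O_A(\e^2c_j^2)$ in $L^1$. The proposition now follows from \eqref{Nprime}.
\end{proof}

Integrating in $x$ and $t$, we find $\|u_j(t)\|_{L^2}^2\le(1+C_A\e^2)c_j^2$. This is \eqref{B1} with constant $2$. In particular,
\begin{equation}\label{mass}
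\|M_j^\sharp\|_{L^\infty_tL^1_x}\lesssim c_j^2,\qquad\|M_j^a+\wt M_j^a\|_{L^\infty_tL^1_x}\lesssim\la_j^ac_j^2 .
\end{equation}

\section{Decay estimates}\label{secD}

Suppose that $\pa_tM+\pa_xF=R$ and $\pa_tM'+\pa_xF'=R'$, with all of $M,F,R,M',F',R'$ integrable. Differentiating $\iint_{x>x'}M(x)M'(x')\,dx\,dx'$ in time gives
\begin{equation}\label{Mor}
\Big|\iint(FM'-MF')\,dx\,dt\Big|\le2\big(\|M\|_{L^\infty_tL^1_x}+\|R\|_1\big)\big(\|M'\|_{L^\infty_tL^1_x}+\|R'\|_1\big).
\end{equation}
For $f,g$ with compact spectra in $(0,\infty)$, let
\[
J(f,g)=\int\big(F^1[f]M^0[g]-M^1[f]F^0[g]-F^0[f]M^1[g]+M^0[f]F^1[g]\big)dx .
\]

\begin{lemma}\label{pos}
We have $J(f,g)\ge0$. If $j,k$ are positive bands with $1\le\la_j/\la_k\le100$, then
\[
\sup_y\|\pa_x(u_j\bar u_k^y)\|_2^2\lesssim\la_j^{1/2}\sup_y\int_0^TJ(u_j,u_k^y)\,dt .
\]
\end{lemma}

\begin{proof}
View $J$ as a form in $(f,\bar f,g,\bar g)$. On $\{\Delta=0\}$ put
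\[
\zeta=\xi_1-\xi_4=\xi_2-\xi_3,\qquad\eta_r=r\xi_1+(1-r)\xi_4,\qquad\eta_r'=r\xi_2+(1-r)\xi_3 .
\]
Since $\eta_r-\eta_r'=\xi_1-\xi_2$ for all $r$, the symbol of $J$ is
\begin{align*}
\zeta\Big(\frac{\Lambda(\xi_1)-\Lambda(\xi_2)}{\xi_1-\xi_2}-\frac{\Lambda(\xi_4)-\Lambda(\xi_3)}{\xi_4-\xi_3}\Big)
&=\zeta^2\int_0^1\frac{\Lambda'(\eta_r)-\Lambda'(\eta_r')}{\eta_r-\eta_r'}\,dr\\
&=\frac32\zeta^2\int_0^1\!\!\int_0^\infty e^{-\tau\sqrt{\eta_r}}\,e^{-\tau\sqrt{\eta_r'}}\,d\tau\,dr .
\end{align*}
Let $B_{r,\tau}(f,\bar g)$ be the bilinear form with symbol $e^{-\tau\sqrt{\eta_r}}$ in the variables $(\xi_1,\xi_4)$. We have shown that
\[
J(f,g)=\frac32\int_0^1\!\!\int_0^\infty\|\pa_xB_{r,\tau}(f,\bar g)\|_{L^2}^2\,d\tau\,dr .
\]
Let $\la=\la_j$ and $\tau\le\la^{-1/2}$. The symbol $e^{\tau\sqrt{\eta_r}}$, cut off smoothly near the two bands, has a kernel bounded by $K(y_1,y_2)=C\la^2(1+\la|y_1|+\la|y_2|)^{-3}$, uniformly in $r$ and $\tau$. By Cauchy--Schwarz,
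\[
\|\pa_x(u_j\bar u_k^y)\|_2^2\lesssim\iint K(y_1,y_2)\,\|\pa_xB_{r,\tau}(u_j,\bar u_k^{\,y+y_2-y_1})\|_2^2\,dy_1dy_2 .
\]
Now average over $r\in[0,1]$ and $\tau\in[0,\la^{-1/2}]$.
\end{proof}

\subsection{The $L^6$ bound}
By symmetry let $j$ be positive. Apply \eqref{Mor} with $M=M_j^1+\wt M_j^1$ and $M'=M_j^0+\wt M_j^0$. By \eqref{law1} and \eqref{mass}, the right side is $O(\la_jc_j^2d_j^2)+O_A(\e^4\la_jd_j^4)$. The last term can be omitted, because the product $\|R\|_1\|R'\|_1$ does not arise in the derivation of \eqref{Mor}. We use this sharper form of \eqref{Mor} throughout the section.

On the left side, the quartic part is $\frac12\int_0^TJ(u_j,u_j)\,dt\ge0$. The sextic part is given by \eqref{corr2}. The octic part is $O_A(\e^2\la_jc_j^2d_j^2)$, by \eqref{B2} and two $L^\infty$ bounds. Therefore
\begin{equation}\label{L6}
\la_j^{3/2}\|u_j\|_6^6\lesssim\big\||D|^{1/4}\chi_j^{2/3}(D)u\big\|_6^6\lesssim\la_jc_j^2d_j^2=\la_j^{3/2}e_j^2d_j^2 .
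\end{equation}
This is \eqref{B2} with a constant independent of $A$.

\subsection{Bilinear bounds at comparable frequencies}
Let $j,k$ be positive bands with $1\le\la_j/\la_k\le100$. Apply \eqref{Mor} to $M_j^1+\wt M_j^1$ and $(M_k^0+\wt M_k^0)^y$, then to $M_j^0+\wt M_j^0$ and $(M_k^1+\wt M_k^1)^y$, and subtract. The quartic part is $\int_0^TJ(u_j,u_k^y)\,dt$. The sextic and octic parts are $O(\la_jc_j^2d_j^2)$, by H\"older's inequality and the improved bound \eqref{L6}. So Lemma \ref{pos} gives
\[
\sup_y\|\pa_x(u_j\bar u_k^y)\|_2^2\lesssim\la_j^{3/2}c_j^2d_j^2,
\]
which improves \eqref{B4}. If $j,k$ are also separated, then $u_j\bar u_k^y$ has spectrum in $\{|\zeta|\gtrsim\la_j\}$, and \eqref{B3} is improved as well. Pairs of negative bands follow by reflection.

\subsection{Bilinear bounds for well separated velocities}
It remains to improve \eqref{B3} when $\la_j>100\la_k$, or when $j,k$ have opposite signs. Let $v_j=\pm\frac32\la_j^{1/2}$ be the value of $\Lambda'$ at the center of $j$. In both cases $|v_j-v_k|\ge\la_j^{1/2}$. Since the bands have relative width $O(\delta)$, the difference $F_j^0-v_jM_j^0$ is a form in $(u_j,\bar u_j)$ of size $O(\delta)\la_j^{1/2}$. With $\mathcal B=\sup_y\|u_ju_k^y\|_2<\infty$, we have
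\[
\iint\big(F_j^0(M_k^0)^y-M_j^0(F_k^0)^y\big)=(v_j-v_k)\|u_ju_k^y\|_2^2+O(\delta)\la_j^{1/2}\mathcal B^2 .
\]
For $\delta$ small, the supremum over $y$ of the absolute value is at least $\frac12\la_j^{1/2}\mathcal B^2$.

If $\la_j>100\la_k$, apply \eqref{Mor} to $M_j^\sharp$ and $(M_k^\sharp)^y$. Every band $j'\approx j$ is separated from every band $k'\approx k$. By Proposition \ref{sharp} and \eqref{B3}, the corrections contribute $O_A(\e^2\la_j^{1/2}e_j^2d_k^2)$. If $\la_j\le100\la_k$, use $M_j^0+\wt M_j^0$ and $(M_k^0+\wt M_k^0)^y$ instead, and bound the corrections by \eqref{L6}. In both cases
\[
\la_j^{1/2}\mathcal B^2\lesssim c_j^2d_k^2,
\]
that is, $\mathcal B\lesssim e_jd_k$. This completes the proof of Proposition \ref{Boot}.\qed

\appendix
\section{Local theory}\label{secL}

For completeness we prove the local results in the form used above. We claim that
\begin{equation}\label{HL2}
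|\HH_n[f_1,\dots,f_n]|\le C^n\|f_1\|_{L^2}\|f_2\|_{L^2}\prod_{i\ge3}\|f_i\|_{H^1}.
\end{equation}
To see this, apply Lemma \ref{kern} and put the two highest frequencies in $L^2$. They are comparable up to a factor $2n$, and are summed by Cauchy--Schwarz. The other factors go in $L^\infty$, where
\[
\sum_{\la_k\le\la}\ell_k\|P_kf\|_{L^\infty}\lesssim\min\big(\|f\|_{H^1},\langle\la\rangle\|f\|_{L^2}\big).
\]
Whenever $f_1$ or $f_2$ is estimated in $L^\infty$, one of the two highest factors lies in $H^1$ and absorbs $\langle\la\rangle$.

Define $G$ by $\langle G,f\rangle=\HH_n[f_1,\dots,f_{n-1},f]$. An output at frequency $\la$ requires an input at frequency at least $\la/(2n)$. So \eqref{HL2} implies, for $r>0$,
\begin{equation}\label{tame}
\|G\|_{H^r}\lesssim_rn^rC^n\sum_i\|f_i\|_{H^r}\prod_{l\ne i}\|f_l\|_{H^1}.
\end{equation}

\begin{proposition}\label{local}
There is $\e_*>0$ such that the following hold.

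\emph{(i)} Two solutions $u,u'\in C([0,T];H^3)$ of \eqref{equ}, with $H^3$ norms at most $2\e_*$, satisfy
$\|(u-u')(t)\|_{L^2}\lesssim e^{Ct}\|(u-u')(0)\|_{L^2}$.

\emph{(ii)} If $u_0\in H^\infty$ and $\|u_0\|_{H^3}\le\e_*$, then there are $T^*>0$ and a solution $u\in C([0,T^*);H^{N+1})$ with $\|u\|_{H^3}\le2\e_*$. If $\|u\|_{H^3}\le\e_*$ on $[0,T^*)$, then $T^*=\infty$.
\end{proposition}

\begin{proof}
(i) By \eqref{HL2}, the relative energy $\mathcal R=\HH(u')-\HH(u)-\langle\nabla\HH(u),u'-u\rangle$ is comparable to $\|u'-u\|_{L^2}^2$. Since $i\Lambda$ is skew-adjoint,
\[
\frac{d\mathcal R}{dt}=\big\langle u_t,\nabla\HH(u')-\nabla\HH(u)-\nabla^2\HH(u)(u'-u)\big\rangle\lesssim\|u_t\|_{H^1}\mathcal R .
\]
If the two equations have forcing terms, the right side increases by at most a constant times their $L^2$ norms.

(ii) Let $\Pi=\mathbf 1_{|D|\le R}$. Solve the ordinary differential equation $u_t=-i\Lambda\Pi\nabla\HH(u)$, $u(0)=\Pi u_0$, in $\Pi L^2$, for as long as $\|u\|_{H^3}\le2\e_*$. We estimate time derivatives, as in \cite{RT}. Let
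\[
u^{(l)}=\pa_t^lu,\qquad\Sigma_q=\sum_{l\le q}\|u^{(l)}\|_{H^{3(q-l)/2}},\qquad G_q=\pa_t^q\nabla\HH(u)-\nabla^2\HH(u)u^{(q)}.
\]
By \eqref{tame}, $\Sigma_2\lesssim\e_*$. We claim that, for $3\le q\le N$ and $l<q$,
\begin{equation}\label{lev}
\begin{gathered}
\|\pa_t^l(\nabla\HH(u)-u)\|_{H^{3(q-l)/2}}+\|\pa_tG_q\|_{L^2}\le C\Sigma_2^2\Sigma_q+C(\Sigma_{q-1}),\\
\|G_q\|_{L^2}\le C(\Sigma_{q-1}).
\end{gathered}
\end{equation}
Expand by the Leibniz rule. Use \eqref{tame} for the first norm. For the other two use \eqref{HL2}, with the highest time derivative in $L^2$. Assign to a factor $\|u^{(i)}\|_{H^r}$ the level $i+2r/3$. Every level that occurs is at most $q$. If one factor has level greater than $q-1$, then all others have level at most $2$, and this case does not occur for $G_q$. The series converge because all but $q+2$ of the factors are $\|u\|_{H^1}\le2\e_*$. This proves \eqref{lev}.

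The identity $\Lambda u^{(l)}=iu^{(l+1)}-\Lambda\Pi\pa_t^l(\nabla\HH(u)-u)$ and \eqref{lev} give $\Sigma_q\lesssim\|u^{(q)}\|_{L^2}+C(\Sigma_{q-1})$. Consider
\[
E_q=\tfrac12\langle\nabla^2\HH(u)u^{(q)},u^{(q)}\rangle+\langle G_q,u^{(q)}\rangle\ge\tfrac14\|u^{(q)}\|_{L^2}^2-C(\Sigma_{q-1}).
\]
Since $\pa_tu^{(q)}=-i\Lambda\Pi(\nabla^2\HH(u)u^{(q)}+G_q)$, skew-adjointness yields
\[
\frac{dE_q}{dt}=\tfrac12\big\langle(\pa_t\nabla^2\HH(u))u^{(q)},u^{(q)}\big\rangle+\langle\pa_tG_q,u^{(q)}\rangle\le C(\Sigma_{q-1})\big(1+\|u^{(q)}\|_{L^2}^2\big).
\]
By Gronwall's inequality and induction on $q$, $\Sigma_N$ is bounded on bounded time intervals, uniformly in $R$, as long as $\|u\|_{H^3}\le2\e_*$. In particular the approximate solutions are uniformly Lipschitz in $H^3$.

Let $T^*>0$ be the supremum of the times $T$ such that $\|u\|_{H^3}<2\e_*$ on $[0,T]$ for all large $R$. On such intervals the approximate solutions solve \eqref{equ} up to errors that are $O(R^{-1})$ in $L^2$. By the proof of (i) and interpolation, they converge in $C([0,T];H^{N+1})$ to a solution. Suppose that $T^*<\infty$ and that this solution satisfies $\|u\|_{H^3}\le\e_*$ on $[0,T^*)$. Then the Lipschitz bound keeps the approximate solutions below $2\e_*$ beyond $T^*$, a contradiction.
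\end{proof}

Uniqueness in Theorem \ref{Main} holds without assuming that the second solution is small. By (i) and continuity in $H^3$, the set of times at which it agrees with ours is open and closed.

\begin{thebibliography}{99}

\bibitem{ABZ} Alazard, T., Burq, N. and Zuily, C. On the water-wave equations with surface tension. \emph{Duke Math. J.} 158 (2011).

\bibitem{AD} Alazard, T. and Delort, J.-M. Global solutions and asymptotic behavior for two dimensional gravity water waves. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).

\bibitem{AM} Alazard, T. and M\'etivier, G. Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves. \emph{Comm. Partial Differential Equations} 34 (2009).

\bibitem{Am} Ambrose, D. M. Well-posedness of vortex sheets with surface tension. \emph{SIAM J. Math. Anal.} 35 (2003).

\bibitem{BB} Benjamin, T. B. and Bridges, T. J. Reappraisal of the Kelvin--Helmholtz problem. Part 1. Hamiltonian structure. \emph{J. Fluid Mech.} 333 (1997).

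\bibitem{CO} Caflisch, R. and Orellana, O. Singular solutions and ill-posedness for the evolution of vortex sheets. \emph{SIAM J. Math. Anal.} 20 (1989).

\bibitem{CKSTT} Colliander, J., Keel, M., Staffilani, G., Takaoka, H. and Tao, T. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{GMS1} Germain, P., Masmoudi, N. and Shatah, J. Global solutions for the gravity water waves equation in dimension 3. \emph{Ann. of Math.} 175 (2012).

\bibitem{GMS2} Germain, P., Masmoudi, N. and Shatah, J. Global existence for capillary water waves. \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem{HLS} Hou, T. Y., Lowengrub, J. S. and Shelley, M. J. The long-time motion of vortex sheets with surface tension. \emph{Phys. Fluids} 9 (1997).

\bibitem{IPT} Ifrim, M., Pineau, B. and Tataru, D. Rough global solutions for 3D gravity waves with nonlocalized data. arXiv:2611.36584.

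\bibitem{ITcap} Ifrim, M. and Tataru, D. The lifespan of small data solutions in two dimensional capillary water waves. \emph{Arch. Ration. Mech. Anal.} 225 (2017).

\bibitem{IT1} Ifrim, M. and Tataru, D. Global solutions for 1D cubic defocusing dispersive equations: Part I. \emph{Forum Math. Pi} 11 (2023).

\bibitem{IT3} Ifrim, M. and Tataru, D. Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schr\"odinger flow. Preprint (2023).

\bibitem{IT4} Ifrim, M. and Tataru, D. Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations. Preprint (2024).

\bibitem{IP1} Ionescu, A. D. and Pusateri, F. Global solutions for the gravity water waves system in 2D. \emph{Invent. Math.} 199 (2015).

\bibitem{IP2} Ionescu, A. D. and Pusateri, F. Global regularity for 2D water waves with surface tension. \emph{Mem. Amer. Math. Soc.} 256 (2018).

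\bibitem{La} Lannes, D. A stability criterion for two-fluid interfaces and applications. \emph{Arch. Ration. Mech. Anal.} 208 (2013).

\bibitem{PV} Planchon, F. and Vega, L. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem{RT} Rousset, F. and Tzvetkov, N. Transverse instability of the line solitary water-waves. \emph{Invent. Math.} 184 (2011).

\bibitem{SZ} Shatah, J. and Zeng, C. Local well-posedness for fluid interface problems. \emph{Arch. Ration. Mech. Anal.} 199 (2011).

\bibitem{Tao} Tao, T. Global regularity of wave maps II. Small energy in two dimensions. \emph{Comm. Math. Phys.} 224 (2001).

\bibitem{Wu1} Wu, S. Almost global wellposedness of the 2-D full water wave problem. \emph{Invent. Math.} 177 (2009).

\bibitem{Wu2} Wu, S. Global wellposedness of the 3-D full water wave problem. \emph{Invent. Math.} 184 (2011).

\end{thebibliography}
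\end{document}
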